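# On the stability of Type I neckpinch singularities of the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adapting the modulation method that Chen, Hou, Nguyen and Wang developed for the complex Ginzburg–Landau equation, we prove that Type I cylindrical singularities of the Ricci flow are stable. On a closed manifold of any dimension $n\ge3$, the metrics whose first singularity is of Type I and modelled on cylinders $\mathbb R^k\times\mathbb S^{n-k}$ form a $C^0$-open set. No symmetry, curvature condition or nondegeneracy is assumed. Nondegenerate neckpinches form an open subset, which is nonempty on every closed manifold and for every $1\le k\le n-2$. We determine their log-corrected profile in a full neighborhood of the singularity. The proof modulates the whole 2-jet of the squared neck radius, so that the remainder vanishes to third order and contracts in a weighted norm.

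## 1. Introduction

We study the Ricci flow
$$\partial_tg=-2\operatorname{Ric}(g)\tag{RF}$$
on a connected manifold $M$ of dimension $n\ge3$. All flows are smooth and complete, with curvature bounded on compact time intervals. A singularity at time $T<\infty$ is of *Type I* if $|\mathrm{Rm}|\le C/(T-t)$. Blowups at a singular point are then nonflat shrinking solitons [EMT]. The basic noncompact solitons are the cylinders $\mathbb R^k\times\mathbb S^q$, which describe the pinching of a neck.

Angenent and Knopf constructed rotationally symmetric Type I neckpinches on spheres [AK1] and found their log-corrected asymptotics [AK2]. Isenberg, Knopf and Šešum treated warped Berger metrics [IKS]. These families are open within their symmetry classes. Cylinders are conjectured to be stable singularity models in general; see Carson, Isenberg, Knopf and Šešum [CIKS], who prove a weak form of this among warped products. In dimension three, Perelman's theory [P] constrains the singularities of every flow, but it allows Type II behavior, and it has no general counterpart in higher dimensions.

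Much is now known about a single flow near a cylindrical singularity. Colding and Minicozzi proved rigidity of cylinders [CM], and Fang and Li proved strong uniqueness of cylindrical tangent flows [FL]. Bamler and Lai gave another proof of uniqueness and studied ancient solutions through ordinary differential inequalities [BL]. Stability under arbitrary perturbations of the initial metric was recently obtained for a different model, the asymptotically conical blowdown soliton, by Shin [Sh] and by Kim and Ozuch [KO].

For mean curvature flow, asymmetric neckpinches were constructed in [GKS, GK], and stability results appear in [SS, SX, CDS]. The openness theorems of [SX, CDS] concern nondegenerate singularities. For the energy-critical heat equation, Type I blowup is known to be stable by a Liouville theorem [CMR].

The purpose of this paper is to prove stability of Type I cylindrical singularities of (RF), including the degenerate ones, under all small perturbations of the initial metric.

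### 1.1 Main result

Let $(N,g_N)$ be a closed connected manifold of dimension $2\le q\le n-1$ with $\operatorname{Ric}=\frac12g_N$, and let $k=n-q$. We write
$$\mathcal C=\mathbb R^k\times N,\qquad \mathcal C_L=\{|x|\le L\}\times N,\qquad \bar g(t)=dx^2+(1-t)g_N,\qquad \bar g=\bar g(0).$$
With $\Delta_L$ the Lichnerowicz Laplacian, we assume that $N$ is strictly linearly stable:
$$\text{each eigentensor of }-\Delta_L\text{ on }N\text{ with eigenvalue}\le1\text{ has the form }c\,g_N+\mathcal L_Xg_N.\tag{1.1}$$

Round spheres and their quotients satisfy (1.1). On trace-free tensors, $-\Delta_L=-\Delta+\frac q{q-1}>1$. On tensors $fg_N$, only spherical harmonics of degree $0$ and $1$ have eigenvalue $\le1$, and in degree $1$ the tensor $fg_N$ is a multiple of $\nabla^2f$.

Fix any finite nonempty family $\mathfrak C$ of $n$-dimensional cylinders satisfying (1.1). A point $p$ is the *center of an $\epsilon$-neck* of scale $r$ if, for some $\mathcal C\in\mathfrak C$, there is an embedding $\phi:\mathcal C_{1/\epsilon}\to M$ with
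$$p\in\phi(\{0\}\times N),\qquad \|r^{-2}\phi^*g-\bar g\|_{C^{\lfloor1/\epsilon\rfloor}}<\epsilon .$$

The singular set $\Sigma$ of a flow on $[t_0,T)$ consists of the points that have no neighborhood on which $|\mathrm{Rm}|$ stays bounded. For closed $M$, let $\mathcal O$ be the set of smooth metrics whose maximal flow forms a *Type I neckpinch*. This means that:

- $T<\infty$ and the singularity is of Type I;
- for each $p\in\Sigma$, the spaces $(M,(T-t_i)^{-1}g(t_i),p)$ converge smoothly to a member of $\mathfrak C$ along some sequence $t_i\to T$.

**Theorem 1 (Stability of Type I neckpinches).**

(i) (Openness) *If $M$ is closed, then $\mathcal O$ is open among smooth metrics in the $C^0$ topology. Every flow starting in $\mathcal O$ has the following property:*
$$\text{for each }\eta>0,\text{ all points of sufficiently large curvature are centers of }\eta\text{-necks}.\tag{1.2}$$

(ii) (A criterion on the initial data) *There are $c_0,\epsilon_0>0$, depending only on $\mathfrak C$, with the following property. Let $(M,g_0)$ be complete and nonflat, with bounded curvature. Suppose that every point with $|\mathrm{Rm}|\ge c_0\sup|\mathrm{Rm}|$ is the center of an $\epsilon_0$-neck. Then the maximal flow has $T<\infty$, satisfies (1.2), and obeys*
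$$R\le \frac n{T-t},\qquad|\mathrm{Rm}|\le \frac C{T-t}.$$
*If $M$ is closed, then $g_0\in\mathcal O$.*

**Remark 1 (Examples).** The set $\mathcal O$ contains the neckpinches of [AK1] when $\mathbb R\times\mathbb S^{n-1}\in\mathfrak C$. So these are stable under perturbations without symmetry. The singular set need not be a single fiber, as $\mathbb S^1\times\mathbb S^{n-1}$ shows. Part (ii) applies to all metrics on $\mathcal C$ that are uniformly close to $\bar g$ in enough derivatives, with no decay at infinity. Since $\mathfrak C$ is arbitrary, a small perturbation creates no new type of cylinder.

**Remark 2 (Scope).** Theorem 1 concerns the first singular time. It says nothing about Type II singularities, and we make no claim of density.

The second theorem gives the asymptotics.

**Theorem 2 (Existence and stability of the log-corrected profile).** *Let $M$ be closed, let $g_0\in\mathcal O$, and let $p\in\Sigma$ be modelled on $\mathbb R^k\times N^q$.*

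(i) (Blowup rate) *There is an integer $0\le\ell\le k$ such that*
$$(T-t)R(p,t)=\frac q2-\frac{q\ell+o(1)}{4|\log(T-t)|}\qquad\text{as }t\to T.\tag{1.3}$$
*We call $p$ nondegenerate if $\ell=k$.*

(ii) (Profile) *Let $p$ be nondegenerate, and put $d=d_{g(t)}(p,p')$. Then, uniformly as $T-t+d^2\to0$,*
$$\frac{q}{2R(p',t)}=(1+o(1))\Big(T-t+\frac{d^2}{4|\log(T-t+d^2)|}\Big).\tag{1.4}$$

(iii) (Stability and existence) *The metrics in $\mathcal O$ all of whose singular points are nondegenerate form a $C^0$-open set. If $\mathfrak C$ contains a round cylinder $\mathbb R^k\times\mathbb S^{n-k}$, this set is nonempty for every closed $M^n$.*

**Remark 3 (Relation to known asymptotics).** For $k=1$, (1.4) agrees with the symmetric profile of [AK2]. Where $T-t\ll d^2/|\log d|$, it gives $R\sim4q|\log d|/d^2$. The alternative behind (1.3) is the familiar one for the quadratic mode on a cylinder (compare [SX, BL]), and we claim no novelty for it.

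### 1.2 Dynamic rescaling with the Hessian as a modulation parameter

Our method comes from Chen, Hou, Nguyen and Wang [CHNW], who build on [HNW]. They use more modulation parameters than the equation has symmetries, enough to fix the entire 2-jet of the solution at one point. The remainder then vanishes to third order and is damped in a singularly weighted norm. The extra parameters form a matrix, and its Riccati equation produces the log correction. We use this scheme as follows.

*Step 1 (Renormalization).* Around a fixed point of $M$, we write the rescaled metric as
$$dx^2+\big(1+b\cdot x+\tfrac12x^TAx\big)g_N+e,$$
where the fiber average of the vertical trace of $e$ is $O(|x|^3)$. In [CHNW] the Hessian is definite and is frozen by an anisotropic change of variables. Here $A$ itself is the parameter, so it may be singular or indefinite.

*Step 2 (Law of the parameters).* When the squared scale shrinks by a factor $\theta$, the parameters change to leading order by $b\mapsto\theta^{-1/2}b$ and $A\mapsto A-2|\log\theta|A^2$.

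*Step 3 (Damping).* The remainder contracts in norms with the weights $\langle x\rangle^{-3}$ and $|x|^{-3}$. No shooting argument is needed.

Cubic weights and estimates over long renormalization steps go back to Bricmont and Kupiainen [BK]. Localization to a slowly growing region by pseudolocality is also used in [SX, CDS, BL].

### 1.3 Ideas of the neckpinch analysis

**Difficulties.** Two features of the problem are absent from [CHNW].

**1.** Diffeomorphism invariance creates further neutral and unstable modes, and the manifold looks like a cylinder only locally.

**2.** The Riccati law amplifies negative eigenvalues of $A$. When $A$ is degenerate, a translation cannot remove the unstable parameter $b$. Both problems arise on perturbing a degenerate neckpinch.

**Ideas and strategy.** For the first difficulty, we work in discrete steps and choose a new DeTurck gauge at each step.

For the second, we use that a neck of scale $r$ at time $t$ predicts the singular time $t+r^2$. Under a Type I bound, no nearby point can predict a time much earlier than $T$. So if the prediction at the center is accurate, the polynomial $b\cdot x+\frac12x^TAx$ is almost nonnegative. This controls $b$ and the negative part of $A$. If the prediction is too late, time $T$ arrives before the instability can destroy the neck. Recentering at distant points is a classical device for the heat equation [HV].

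The argument also improves the Type I constant that it assumes. This closes a continuity argument for the perturbed flows.

**Organization of the paper.** Section 2 sets up the rescaling. Section 3 shows that necks persist under a Type I bound. Section 4 derives the asymptotics and proves Theorems 1 and 2.

**Notations.** On $\mathcal C$, norms and covariant derivatives refer to $\bar g$. All the metrics $\bar g(t)$ have the same connection. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, and $|A|$ is the operator norm.

**Parameters.** The number $\theta\in(0,10^{-3}]$ is fixed after Lemma 4 and depends only on $\mathfrak C$. We put $S=|\log\theta|$. Constants $c,C$ depend on $\mathfrak C$ and $\theta$, and from Section 3.3 on also on the Type I constant $K$. A subscript $j$ indicates dependence on the number of derivatives.

## 2. Dynamic rescaling formulation for necks

### 2.1 Symmetries and renormalization

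For $\vartheta>0$ put
$$D_\vartheta(y,z)=(\sqrt\vartheta\,y,z),\qquad \mathcal R_\vartheta h=\vartheta^{-1}D_\vartheta^*h .$$
Then $\mathcal R_\vartheta\,\bar g(1-\vartheta)=\bar g$. We first record that a neck follows the shrinking cylinder over a bounded range of scales.

**Lemma 1.** *Given $\vartheta_0,\eta\in(0,1)$, there is $\epsilon>0$ with the following property. Let $g(t)$, $0\le t\le t_1\le1-\vartheta_0$, be a Ricci flow, and let $\phi$ be an $\epsilon$-neck of scale $1$ for $g(0)$. Then*
$$\|\phi^*g(t)-\bar g(t)\|_{C^{\lfloor1/\eta\rfloor}(\mathcal C_{1/\eta})}\le\eta\qquad\text{on }[0,t_1].$$

*Proof.* We use pseudolocality in the following form ([P, Theorem 10.3], [Lu]). If initially $|\mathrm{Rm}|\le\rho^{-2}$ on $B(p,\rho)$ and this ball has volume at least $v\rho^n$, then $|\mathrm{Rm}|(p,t)\le(c\rho)^{-2}$ for $t\le(c\rho)^2$ while the flow exists. Here $c=c(n,v)$.

Take a sequence of flows and necks with $\epsilon_i\to0$. Suppose that $\phi_i^*g_i(s)\to\bar g(s)$ in $C^\infty_{loc}$, which holds for $s=0$. Pseudolocality gives $c'=c'(\vartheta_0)>0$ such that, on each compact set and for large $i$, $|\mathrm{Rm}|\le1/c'$ during $[s,s+c']$. Shi's estimates with initial derivative bounds [MT, Theorem 3.29] then give smooth subsequential convergence.

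The limit is a complete flow of bounded curvature starting from $\bar g(s)$. By uniqueness in this class [CZ], it equals $\bar g(t)$. Finitely many repetitions cover the whole time interval. ∎

To break diffeomorphism invariance we use the Ricci–DeTurck equation
$$\partial_tg=-2\operatorname{Ric}(g)+\mathcal L_Wg,\qquad W^c=g^{ab}\big(\Gamma(g)^c_{ab}-\Gamma(\bar g)^c_{ab}\big).\tag{2.1}$$
It has the form $\partial_tg=g^{ab}\nabla_a\nabla_bg+\mathcal F(t,g,\nabla g)$. For $h=g-\bar g(t)$ it reads
$$\partial_th=\Delta_{L,\bar g(t)}h+\mathcal Q(h),\tag{2.2}$$
where $\mathcal Q$ is smooth in $(t,h,\nabla h,\nabla^2h)$ and vanishes to second order at $h=0$.

**Lemma 2.** *Given a small $\eta_1>0$, there are an integer $m\ge3$ and $L_0$ with the following property. Let $g(t)$, $0\le t\le t_1\le1-\theta^3$, be a Ricci flow. Let $L\ge L_0$, and let $\phi:\mathcal C_L\to M$ be an embedding with $\|\phi^*g(0)-\bar g\|_{C^m}\le1/L$.*

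*Then there are diffeomorphisms $F_t$ of $\mathcal C$, with $F_0=\mathrm{id}$, that move points by at most $1$, such that $\tilde g=(F_t)_*\phi^*g(t)$ solves (2.1) on $\mathcal C_{L/2}$. On this set:*

- *$\partial_tF_t\circ F_t^{-1}=-W(\tilde g)$;*
- *$\|\tilde g-\bar g(t)\|_{C^1}\le\eta_1$, and $\tilde g$ is uniformly Hölder continuous in $t$;*
- *$|\nabla^j\tilde g|\le C_j$ for $t\ge1/4$.*

*Proof.* Apply Lemma 1 at every point of $\mathcal C_{3L/4}$. For large $m$ and $L_0$, the tensor $\phi^*g(t)-\bar g(t)$ is as small as we wish in $C^4$ there. By (RF), its time derivative is small in $C^2$. Let $\chi$ be a cutoff equal to $1$ on $\mathcal C_{2L/3}$ and supported in $\mathcal C_{3L/4}$, and put
$$\hat g(t)=\bar g(t)+\chi\,(\phi^*g(t)-\bar g(t)).$$

Let $F_t:(\mathcal C,\hat g(t))\to(\mathcal C,\bar g)$ solve the harmonic map heat flow from the identity. In exponential coordinates this is a semilinear parabolic system for a vector field, and the zero field solves it when $\hat g(t)=\bar g(t)$. The implicit function theorem in the uniform space $C^{2+\alpha,1+\alpha/2}$ gives a small solution on $[0,t_1]$. It is smooth because $\hat g$ is smooth.

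So $F_t$ is a diffeomorphism that is $C^2$-close to the identity. DeTurck's computation shows that $(F_t)_*\hat g$ solves (2.1) on $\mathcal C_{2L/3-1}$. The last bound is interior regularity for (2.1). ∎

We fix $\eta_1$ so small that $\tilde g$ is uniformly equivalent to $\bar g(t)$. This fixes $m$.

### 2.2 Charts and normalization conditions

For a symmetric 2-tensor $h$ on $\mathcal C_L$, let $\Pi h(x)$ be the average of $\frac1q\operatorname{tr}_{g_N}h$ over $\{x\}\times N$. Define
$$\|h\|_L=\max_{j\le3}\sup_{\mathcal C_L}\frac{|\nabla^jh|}{\langle x\rangle^3},\qquad [h]_L=\sup_{0<|x|\le L}\frac{|\Pi h(x)|}{|x|^3}.$$
We omit $L$ when the suprema are taken over all of $\mathcal C$.

A *chart* at $(p,t)$ of radius $L$ and scale $r$ is an embedding $\phi:\mathcal C_L\to M$, with $p\in\phi(\{0\}\times N)$, such that $G=r^{-2}\phi^*g(t)$ satisfies
$$\Pi G(0)=1,\qquad\|G-\bar g\|_{C^m(\mathcal C_L)}\le1/L .$$
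Put $u=\Pi G$. The modulation parameters are $r$, $b=\nabla u(0)$ and $A=\nabla^2u(0)$. We decompose
$$G=dx^2+(1+P)g_N+e,\qquad P(x)=b\cdot x+\tfrac12x^TAx .\tag{2.3}$$
By construction, $\nabla^j\Pi e(0)=0$ for $j=0,1,2$. We set
$$\mu=|b|+|A|,\qquad\delta=\|e\|_L,\qquad\omega=[e]_L.$$
The vanishing conditions give $\omega\le C\delta$.

A chart may be restricted to a smaller radius. After a dilation that arranges $\Pi G(0)=1$, an $\epsilon$-neck gives a chart of any radius $L\le c/\epsilon$ with $\mu+\delta\le C\epsilon$.

*Recentering.* Suppose that $L$ is large, $\mu+\delta\le L^{-10}$ and $|x_0|\le L/4$. Then $(y,z)\mapsto\phi(x_0+\sqrt{u(x_0)}\,y,z)$ is a chart of radius $L/2$ at each point of $\phi(\{x_0\}\times N)$. Its data satisfy
$$r_{x_0}^2=u(x_0)r^2,\quad b_{x_0}=\frac{\nabla u(x_0)}{\sqrt{u(x_0)}},\quad A_{x_0}=\nabla^2u(x_0),\quad\delta_{x_0}\le CL^3\delta.\tag{2.4}$$
The last bound holds because a translate of $P$ is again a quadratic polynomial.

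The scalar curvature of $dx^2+ug_N$ is
$$\frac q{2u}-\frac{q\Delta u}u-\frac{q(q-3)|\nabla u|^2}{4u^2}.$$
Hence, at the center of a chart with $\mu+\delta$ small,
$$r^2R=\frac q2-q\operatorname{tr}A+O(\mu^2+\delta),\qquad \Big|\nabla\frac q{2R}\Big|_{g(t)}=r\big(|b|+O(\mu^2+\delta)\big).\tag{2.5}$$

### 2.3 Law of the modulation parameters

Let $s(t)=-\log(1-t)$. For $P$ as in (2.3), define
$$P_t=P+t\operatorname{tr}A-s(t)\,|b+Ax|^2-2\operatorname{tr}(A^2)\int_0^ts(t')\,dt',\tag{2.6}$$
and the following 2-tensor on $\mathbb R^k$:
$$B_t=\frac{qt}{2(1-t)}\,dP\otimes dP+qA^2\int_0^t\frac{t'\,dt'}{1-t'} .$$

**Lemma 3.** *Let $L$ be large and $\mu\le L^{-10}$. Then $\bar g(t)+P_tg_N+B_t$ solves (2.1) on $\mathcal C_L\times[0,1-\theta^3]$ up to an error whose $j$-th derivatives are bounded by $C_jL^6\mu^3$.*

*Proof.* Consider a warped product $g_B+ug_N$ with $u=\psi^2$. The horizontal and vertical parts of its Ricci tensor are
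$$\operatorname{Ric}(g_B)-q\frac{\nabla^2\psi}\psi,\qquad\big(\tfrac12-\psi\Delta\psi-(q-1)|\nabla\psi|^2\big)g_N ,$$
with derivatives taken in $g_B$. Also $W=W_B-q\nabla\log\psi$, where $W_B$ is the DeTurck field of $g_B$ relative to $dx^2$. So (2.1) becomes
$$\partial_tu=g_B^{ij}\Big(\partial_{ij}u-\frac{\partial_iu\,\partial_ju}u\Big)-1,$$
$$\partial_tg_B=-2\operatorname{Ric}(g_B)+\mathcal L_{W_B}g_B+\frac q2\,\frac{du\otimes du}{u^2}.$$

Insert $u=1-t+P_t$ and $g_B=dx^2+B_t$. Direct differentiation gives
$$(\partial_t-\Delta)P_t=-\frac{|\nabla P|^2}{1-t},\qquad(\partial_t-\Delta)B_t=\frac q2\,\frac{dP\otimes dP}{(1-t)^2}.$$
Therefore all terms of order at most two in $(b,A)$ cancel. The rest is $O((\mu L^2)^3)$, together with its derivatives. ∎

**Remark 4.** The function $P_t$ is still quadratic in $x$, and its Hessian is $A-2s(t)A^2$. This is the Riccati law $dA/ds=-2A^2$ to second order.

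## 3. Stability analysis and persistence of necks

This section proves the following theorem. In it, $T$ need not be the maximal time of existence.

**Theorem 3.** *Given $K,\eta>0$, there is $\epsilon>0$ with the following property. Let $g(t)$ be a Ricci flow on $[t_0,T)$, $T<\infty$, with*
$$R\le\frac K{T-t}.\tag{3.1}$$
*Let $p$ be the center of an $\epsilon$-neck at time $t_0$. Then, for all $t\in[t_0,T)$:*

(a) *$p$ is the center of an $\eta$-neck modelled on the same cylinder.*

(b) *$(T-t)R(p,t)\le\frac q2+\eta$. If $p\in\Sigma$, then also $(T-t)R(p,t)\ge\frac q2-\eta$.*

(c) *For every $\eta'>0$, $p$ is the center of an $\eta'$-neck whenever $R(p,t)\ge\Lambda R(p,t_0)$, where $\Lambda=\Lambda(K,\eta,\eta')$.*

### 3.1 Weighted linear estimate

**Lemma 4.** *There are $C_0$ and $\kappa\in(0,\frac12]$, depending only on $\mathfrak C$, with the following property. Let $e_0$ be smooth and compactly supported on $\mathcal C$, with $|e_0|\le\delta\langle x\rangle^3$ and $|\Pi e_0|\le\omega|x|^3$. Let $e(t)$ be the bounded solution of $\partial_te=\Delta_{L,\bar g(t)}e$ with $e(0)=e_0$. For $0<\vartheta\le1/3$,*
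$$e(1-\vartheta)=Y+\mathcal L_Xg_N+\hat P(x)g_N+e^\flat .$$
*Here $Y$ is a constant symmetric tensor on $\mathbb R^k$, $X$ lies in a fixed finite-dimensional space of smooth vector fields on $N$, and $\hat P$ is a polynomial of degree at most two. We have $|Y|+|X|\le C_0\delta$, the coefficients of $\hat P$ are bounded by $C_0\omega$, and*
$$\|\mathcal R_\vartheta e^\flat\|\le C_0\vartheta^\kappa\delta,\qquad[\mathcal R_\vartheta e^\flat]\le C_0\vartheta^{1/2}\omega.\tag{3.2}$$

*Proof.* Constants in this proof are independent of $\vartheta$. The equation preserves the horizontal, mixed and vertical parts of $e$. On each part, the solution operator is the heat semigroup in $x$ at time $1-\vartheta$, composed with a heat semigroup on $N$ at time $s=|\log\vartheta|\ge1$. After applying $\mathcal R_\vartheta$, a mode with eigenvalue $\nu$ on $N$ is evaluated at $x=\sqrt\vartheta y$ and multiplied by the following factor.

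| Part | Operator on $N$ | Factor |
|---|---|---|
| horizontal | $-\Delta$ on functions | $\vartheta^{\nu}$ |
| mixed | Hodge Laplacian on 1-forms | $\vartheta^{\nu-1/2}$ |
| vertical | $-\Delta_L$ | $\vartheta^{\nu-1}$ |

We use two standard smoothing estimates. The semigroup in $x$ turns a bound $\langle x\rangle^3$ into a bound $C_j\langle x\rangle^3$ on $j$ derivatives. On a spectral subspace of $N$ with lowest eigenvalue $\nu$, the semigroup maps $C^0$ to $C^j$ with norm at most $C_je^{-\nu s}$. So all modes with a positive exponent in the table together contribute at most $C\vartheta^\kappa\delta$ to (3.2).

By Bochner's formula every Hodge eigenvalue on 1-forms exceeds $\frac12$, since $N$ has no parallel 1-form. Three kinds of modes remain.

*Horizontal modes constant on $N$.* Such a mode is a matrix function $f(x)$. Put $Y=f(0)$. Treating $\sqrt\vartheta|y|\le1$ and $\sqrt\vartheta|y|\ge1$ separately, we get
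$$\big|\partial_y^j\big(f(\sqrt\vartheta y)-f(0)\big)\big|\le C\sqrt\vartheta\,\delta\langle y\rangle^3,\qquad j\le3.\tag{3.3}$$

*Vertical modes orthogonal to $g_N$, with $\nu\le1$.* By (1.1) these eigentensors are Lie derivatives of $g_N$. On an Einstein manifold, the map $X\mapsto\mathcal L_Xg_N$ intertwines the Hodge and Lichnerowicz Laplacians. Hence $\nu>\frac12$. We put the values of these modes at $x=0$ into $\mathcal L_Xg_N$. By (3.3), the rest contributes at most $C\vartheta^{\nu-1/2}\delta$.

*The mode $f(x)g_N$.* Here $f=e^{(1-\vartheta)\Delta}\Pi e_0$, so $|\partial^jf|\le C_j\min(\omega,\delta)\langle x\rangle^3$. Let $\hat P$ be the second-order Taylor polynomial of $f$ at $0$. Use Taylor's theorem for $|x|\le1$ and the growth bound for $|x|\ge1$. For $j\le3$ this gives
$$\vartheta^{-1}\big|\partial_y^j\,(f-\hat P)(\sqrt\vartheta y)\big|\le C\sqrt\vartheta\,\min(\omega,\delta)\big(|y|^{3-j}+|y|^3\big).$$
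This is the only mode seen by $\Pi$, so both bounds in (3.2) follow. ∎

We now fix $\theta\le10^{-3}$ with $C_0\theta^\kappa\le1/8$.

### 3.2 Nonlinear estimate over one step

**Proposition 1.** *Let $\phi$ be a chart at $(p,t)$ of sufficiently large radius $L$, with $\mu+\delta\le L^{-10}$. Let $\vartheta\in[\theta^3,\theta]$, and suppose that the flow exists at time $t'=t+(1-\vartheta)r^2$. Put*
$$\mathcal E=L^6(\mu^3+\mu\delta+\delta^2)+e^{-L/20}.$$
*Then there is a chart $\phi'$ at $(p,t')$ of radius $2L$ with*
$$r'^2/r^2=\vartheta+(1-\vartheta)\operatorname{tr}A+O(\mu^2+\omega+\mathcal E),\tag{3.4}$$
$$b'=\vartheta^{-1/2}b+O(\mu^2+\omega+\mathcal E),\tag{3.5}$$
$$A'=A-2|\log\vartheta|A^2+O(\omega+\mathcal E),\tag{3.6}$$
$$\delta'\le\tfrac12\delta+C(\mu^2+e^{-L/20}),\qquad\omega'\le\tfrac12\omega+C\mathcal E.\tag{3.7}$$
*Moreover, for every $j\ge0$ and every $\rho\in[L/4,2L]$,*
$$|\nabla^j(G'-\bar g)|\le C_jL^{-7},\qquad \phi(\mathcal C_{\sqrt\vartheta\rho/2})\subset\phi'(\mathcal C_\rho)\subset\phi(\mathcal C_{2\sqrt\vartheta\rho}).\tag{3.8}$$

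*Proof.* After a time shift and a rescaling, the chart is at time $0$ and has scale $1$. Let $F_t$ and $\tilde g$ be given by Lemma 2.

**(a) Comparison with an approximate solution.** Multiply $e$ by a cutoff $\chi(x)\in[0,1]$ that equals $1$ on $\mathcal C_{L/2}$ and is supported in the interior of $\mathcal C_L$. Let $e(t)$ be the linear evolution of the product. Then $|\nabla^je(t)|\le C_j\delta\langle x\rangle^3$ for $j\le3$ and $t\ge0$, and for all $j$ when $t\ge1/4$. Put
$$\hat G=\bar g(t)+P_tg_N+B_t+e(t).$$
By Lemma 3 and (2.2), $\hat G$ solves (2.1) on $\mathcal C_{L/2}$ up to an error of size
$$CL^6\mu^3+C(\mu L^2+\delta L^3)\,\delta L^3\le C\mathcal E .$$
For $t\ge1/4$, the $j$-th derivatives of the error are bounded by $C_j\mathcal E$.

The difference $\zeta=\tilde g-\hat G$ vanishes at $t=0$. Since $\tilde g$ is bounded in $C^1$ and $\hat G$ in $C^2$,
$$\partial_t\zeta=\tilde g^{ab}\nabla_a\nabla_b\zeta+Z_1*\nabla\zeta+Z_0*\zeta+O(\mathcal E)\tag{3.9}$$
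with bounded $Z_0,Z_1$. Therefore
$$(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)|\zeta|^2\le C|\zeta|^2+C\mathcal E^2 .$$
On $\partial\mathcal C_{L/2}$ we have $|\zeta|\le C$. For large $C'$, the function $C'e^{C't}(\mathcal E^2+e^{\langle x\rangle-L/2})$ is an upper barrier for $|\zeta|^2$. Thus $|\zeta|\le C\mathcal E$ on $\mathcal C_{L/3}$.

Local $W^{2,p}$ estimates for (3.9) with zero initial data give $|\nabla\zeta|\le C\mathcal E$ on $\mathcal C_{L/4}$ at all times. Interior Schauder estimates give $|\nabla^j\zeta|\le C_j\mathcal E$ there at time $t'=1-\vartheta$.

The point $F_t(\phi^{-1}p)$ moves with velocity $-W(\tilde g)$. So its $\mathbb R^k$-coordinate $x_1$ at time $t'$ satisfies
$$|x_1|\le C(\mu+\delta+\mathcal E).$$

**(b) Removal of the gauge modes.** Decompose $e(t')$ by Lemma 4. Let $\Phi$ be the time-one flow of $-X/\vartheta$ on $N$, and set
$$\Psi(x,z)=\big(x_1+(I-\tfrac12Y)x,\ \Phi(z)\big).$$
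Then
$$\Psi^*(dx^2+Y)=dx^2+O(\delta^2),\qquad\Phi^*(\vartheta g_N+\mathcal L_Xg_N)=\vartheta g_N+O(\delta^2).$$
The pullback of $P_{t'}g_N$ is $P_{t'}(x_1+x)g_N+O(L^2\mu\delta)$. The terms $B_{t'}$, $\hat Pg_N$ and $e^\flat$ change by at most $C(\mu^2L^2+\delta L^3)(|x_1|+\delta L)\le C\mathcal E$. The same bounds hold for derivatives. Hence, on $\mathcal C_{L/5}$,
$$\Psi^*\tilde g(t')=dx^2+\big(\vartheta+P_{t'}(x_1+x)+\hat P(x)\big)g_N+B_{t'}+e^\flat+E,\tag{3.10}$$
with $|\nabla^jE|\le C_j\mathcal E$.

**(c) Normalization.** Let $u_1=\Pi\Psi^*\tilde g(t')$ and $\vartheta'=u_1(0)$. Define
$$\phi'=\phi\circ F_{t'}^{-1}\circ\Psi\circ D_{\vartheta'},\qquad r'^2=\vartheta'.$$
Then $b'=\nabla u_1(0)/\sqrt{\vartheta'}$ and $A'=\nabla^2u_1(0)$. We have $\Pi B_{t'}=0$, and $\Pi e^\flat$ vanishes to third order at $0$. So (2.6) and (3.10) give (3.4)–(3.6). In particular $\vartheta'/\vartheta$ is close to $1$. Since $2L\sqrt{\vartheta'}<L/5$, the map $\phi'$ is defined on $\mathcal C_{2L}$.

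Let $E_2$ be the second-order Taylor polynomial of $\Pi E$ at $0$. The new remainder is
$$e'=\mathcal R_{\vartheta'}\big(e^\flat+B_{t'}+E-E_2g_N\big).$$
Replacing $\mathcal R_\vartheta$ by $\mathcal R_{\vartheta'}$ in (3.2) costs at most a factor $2$. Thus
$$\delta'\le\tfrac14\delta+C\mu^2+C\mathcal E,\qquad\omega'\le\tfrac14\omega+C\mathcal E .$$
Since $\mathcal E\le L^{-4}(\mu^2+\delta)+e^{-L/20}$, we obtain (3.7).

Formula (3.10) bounds the $j$-th derivatives of $G'-\bar g$ by $C_jL^3(\mu+\delta+\mathcal E)\le C_jL^{-7}$. In particular $\phi'$ is a chart when $L$ is large. The inclusions in (3.8) follow from the formula for $\phi'$, because $F_{t'}$ moves points by at most $1$. ∎

Iterating Proposition 1 with $\vartheta=\theta$, and restricting radii as convenient, gives a *chain* of charts at $(p,t_j)$. We write
$$t_{j+1}=t_j+(1-\theta)r_j^2,\qquad T_j=t_j+r_j^2 .$$
Thus $T_j$ is the singular time predicted by chart $j$. By (3.4),
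$$T_{j+1}-T_j=(t_{j+1}-t_j)\big(\operatorname{tr}A_j+O(\mu_j^2+\omega_j+\mathcal E_j)\big).\tag{3.11}$$
The chain *ends* at $j$ if $t_j<T\le t_{j+1}$. For $j\ge1$, every time $t<T$ in $[t_j,t_{j+1}]$ is reached from chart $j-1$ by one step with a suitable $\vartheta\in[\theta^3,\theta]$.

### 3.3 Estimates over logarithmically many steps

From now on the flow is defined up to time $T$ and satisfies (3.1). For small $\lambda>0$ we put
$$L=L(\lambda)=\lambda^{-1/1000}.$$
The next lemma requires no sign condition on $A$.

**Lemma 5.** *Let $\lambda$ be small, and let $J$ be the least integer with $\theta^J\le\lambda$. Suppose that a chart at $(p,t_0)$ has radius $L/2$ and*
$$|A_0|\le2\lambda,\qquad|b_0|\le\lambda L^2,\qquad\delta_0\le\lambda^{3/2}.$$
*Then its chain, with all radii equal to $L/2$, continues until it ends or reaches the index $J$. Moreover:*

(a) *Each of these charts, and each chart reached from one of index less than $J$ by a step with $\vartheta\in[\theta^3,\theta]$, satisfies*
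$$|t+r^2-T_0|\le C\lambda r_0^2,\qquad|rb-r_0b_0|\le C\lambda r_0,$$
$$|A|\le C\lambda,\qquad\mu^2+\delta\le C\lambda r_0/r,\qquad c\lambda r_0^2\le r^2\le r_0^2 .$$

(b) *If $T\le T_0-\lambda Lr_0^2$, the chain ends at an index less than $J$.*

(c) *In all cases, $T\le T_0+C\lambda r_0^2$.*

*Proof.* Put $\beta_j=\theta^{-j/2}\lambda$. For $j\le J$ we have $\beta_j\le C\lambda^{1/2}$, and $J\le C|\log\lambda|$. We prove by induction that
$$|A_j|\le3\lambda,\qquad|\theta^{j/2}b_j-b_0|\le\lambda,\qquad\delta_j\le\beta_j^{3/2},\qquad\omega_j\le\lambda^{6/5}.\tag{3.12}$$

These bounds hold for $j=0$. They imply $\mu_j\le2\beta_jL^2$, so Proposition 1 applies, with
$$\mathcal E_j\le CL^{12}\beta_j^{5/2}=o(\lambda^{6/5}).$$
Since $\mu_j^2=o(\beta_j^{3/2})$, (3.7) gives the last two bounds in (3.12) at index $j+1$.

The quantity $\xi_j=\mu_j^2+\omega_j+\mathcal E_j$ satisfies
$$\xi_j\le C\lambda L^4,\qquad\theta^{j/2}\xi_j\le C\lambda^{6/5}.$$
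By (3.5) and (3.6), both $\theta^{j/2}b_j$ and $A_j$ change by $O(\lambda^{6/5})$ in each step. Summing over at most $J$ steps closes the induction.

By (3.4), $r_j^2=\theta^jr_0^2(1+O(J\lambda L^4))$. By (3.11),
$$|T_{j+1}-T_j|\le Cr_0^2(\theta^j\lambda+\lambda^{6/5}).$$
These estimates and (3.12) give (a) for the chain. A further step with $\vartheta\in[\theta^3,\theta]$ obeys the same increment bounds, which completes (a).

If the chain reaches $J$, then $T>t_J=T_J-r_J^2\ge T_0-C\lambda r_0^2$. This proves (b).

If the chain ends at some $j\le J$, then $T\le t_{j+1}\le T_j$, and (c) follows from (a). Otherwise (2.5) and (3.1) give
$$\frac1{2r_J^2}\le R(p,t_J)\le\frac K{T-t_J}.$$
Hence $T\le t_J+2Kr_J^2\le T_0+C\lambda r_0^2$. ∎

### 3.4 Lower bound of the Hessian

We impose the following bootstrap assumption.

**Assumption 1.** The chart is *$\lambda$-good*. This means that it has radius $L=L(\lambda)$ and
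$$|A|\le\lambda,\qquad|b|\le\lambda L^{3/2},\qquad\delta\le\lambda^{7/4},\qquad\omega\le\lambda^{5/2}.$$

The *gap* of a chart at time $t$ is $\gamma=(t+r^2-T)/r^2$.

**Lemma 6.** *For small $\lambda$, a $\lambda$-good chart satisfies*
$$P(x)\ge-\gamma-C\lambda\qquad\text{for }|x|\le L/4 .$$
*Consequently,*
$$\gamma\ge-C\lambda,\qquad|b|\le\gamma+C\lambda,\qquad A\ge-\frac{32(\gamma+C\lambda)}{L^2}\,I.\tag{3.13}$$

*Proof.* Recenter the chart at $x$. By (2.4), the new chart satisfies the hypotheses of Lemma 5. Part (c) of that lemma gives
$$1-\gamma=\frac{T-t}{r^2}\le u(x)(1+C\lambda).$$
Here $u=1+P+\Pi e\le2$ and $|\Pi e|\le\lambda^{5/2}L^3\le\lambda$. This proves the bound on $P$.

For (3.13), first take $x=0$. Then take $x=-b/|b|$. Finally, add the inequalities at $x$ and $-x$ for $|x|=L/4$. ∎

### 3.5 Bootstrap argument

Put $\tau_j=\tau_0+jS$, $\lambda_j=1/\tau_j$ and $L_j=L(\lambda_j)$.

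**Proposition 2.** *Let $\tau_0\ge\tau_*(K)$, and suppose that there is a $\lambda_0$-good chart at $(p,t_0)$. Then one of the following alternatives holds.*

(R) *There is $j_*\ge0$ such that chart $j$ is $\lambda_j$-good for $j\le j_*$, and $\gamma_{j_*}>\lambda_{j_*}L_{j_*}$. The chain continues as in Lemma 5, with $\lambda=\lambda_{j_*}$, and ends within $C\log\tau_{j_*}$ further steps. In this case $p\notin\Sigma$.*

(S) *Chart $j$ is $\lambda_j$-good for every $j$, and $t_j\to T$. In this case $p\in\Sigma$, and for all $j\ge0$,*
$$\gamma_j=-\operatorname{tr}A_j+O(\lambda_j^{3/2}),\qquad|b_j|\le C\lambda_j,\tag{3.14}$$
$$A_{j+1}=A_j-2SA_j^2+O(\lambda_j^{5/2}).\tag{3.15}$$

*Proof.* Suppose that chart $j$ is $\lambda_j$-good. Write $\lambda=\lambda_j$ and $L=L_j$.

**Large gap.** If $\gamma_j>\lambda L$, then Lemma 5(b) applies, and the chain ends as stated. Lemma 1, applied to the last chart, bounds the curvature near $p$ up to time $T$. This is case (R).

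**Continuation of the bootstrap assumption.** Suppose that $\gamma_j\le\lambda L$. Then $t_{j+1}<T$, because $\lambda L<\theta$. By (3.13),
$$|b_j|\le2\lambda L,\qquad A_j\ge-C\lambda L^{-1}I .$$
Hence $\mu_j\le3\lambda L$ and $\mathcal E_j\le CL^9\lambda^{11/4}=o(\lambda^{5/2})$. Proposition 1 gives (3.15), together with
$$|b_{j+1}|\le C\lambda L,\qquad\delta_{j+1}\le\tfrac23\lambda_{j+1}^{7/4},\qquad\omega_{j+1}\le\tfrac23\lambda_{j+1}^{5/2}.\tag{3.16}$$

The map $a\mapsto a-2Sa^2$ is increasing on $[-\lambda,\lambda]$. So the eigenvalues of $A_{j+1}$ lie in
$$\big[-\tfrac12\lambda,\ \lambda-2S\lambda^2+C\lambda^{5/2}\big].$$
Since $\lambda_{j+1}\ge\lambda-S\lambda^2$, we get $|A_{j+1}|\le\lambda_{j+1}$. Restricted to the radius $L_{j+1}<2L$, the new chart is $\lambda_{j+1}$-good.

**The infinite chain.** Suppose that the gap is never large. Then $r_i^2\le(2\theta)^{i-j}r_j^2$ for $i\ge j$, so $R(p,t_i)\to\infty$. Thus $t_i\to T$, $T_i\to T$ and $p\in\Sigma$.

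By (3.15), $|A_i-A_j|\le C(i-j)\lambda_j^2$. Summing (3.11) over $i\ge j$ therefore gives
$$T-T_j=(T-t_j)\big(\operatorname{tr}A_j+O(\lambda_j^{3/2})\big).$$
This proves the first formula in (3.14). The second follows from (3.13). ∎

*Proof of Theorem 3.* Choose $\tau_0$ large depending on $K$ and $\eta$. Then choose $\epsilon$ so small that an $\epsilon$-neck gives a $\lambda_0$-good chart. Apply Proposition 2, and put $j_*=\infty$ in case (S). In both cases the intervals $[t_j,t_{j+1}]$ cover $[t_0,T)$.

By (3.8), each chart $j\ge1$ is a neck whose precision tends to $0$ as $\tau_{\min(j,j_*)}\to\infty$. For $j=0$ we use the given neck. Lemma 1 then gives (a). It also shows that $(T_j-t)R(p,t)$ is as close to $q/2$ as we wish on $[t_j,t_{j+1}]\cap[t_0,T)$.

On this interval $T_j-t\ge\theta r_j^2$. We also have $T\le T_j+C\lambda_0r_j^2$. For $j\le j_*$ this is (3.13). For $j>j_*$, Lemma 5(a) and the large gap at $j_*$ give $T<T_j$. This proves the upper bound in (b). If $p\in\Sigma$, then (3.14) gives $|T-T_j|\le C\lambda_0r_j^2$, and the lower bound follows.

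Finally, $R(p,t)\le C(2/\theta)^jR(p,t_0)$ on the same interval, and $j\le j_*+C\log\tau_{j_*}$. A large curvature ratio therefore forces $\min(j,j_*)$ to be large. This proves (c). ∎

## 4. Refined asymptotics

In Sections 4.1 and 4.2 we consider a chain in case (S) of Proposition 2. Since $r_{j+1}^2/r_j^2\to\theta$ and $\gamma_j\to0$, we have
$$r_j^2\sim T-t_j,\qquad|\log r_j^2|\sim\tau_j.\tag{4.1}$$

### 4.1 Asymptotics of the Hessian and blowup rate

**Proposition 3.** *Each ordered eigenvalue of $\tau_jA_j$ converges to $0$ or to $\frac12$. If $\ell$ of them converge to $\frac12$, then (1.3) holds. If $\tau_jA_j\ge\frac14I$ for some $j$, then $\ell=k$.*

*Proof.* Let $\alpha_j\in[-1,1]$ be the $i$-th eigenvalue of $\tau_jA_j$, for a fixed $i$. By (3.15) and Weyl's inequality,
$$\alpha_{j+1}=\alpha_j+S\lambda_jf(\alpha_j)+O(\lambda_j^{3/2}),\qquad f(\alpha)=\alpha(1-2\alpha).\tag{4.2}$$
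Let $\Xi$ be a primitive of $f$. Then
$$\Xi(\alpha_{j+1})-\Xi(\alpha_j)=S\lambda_jf(\alpha_j)^2+O(\lambda_j^{3/2}).$$
The errors are summable. So $\Xi(\alpha_j)$ converges and $\sum\lambda_jf(\alpha_j)^2<\infty$.

Since $\alpha_{j+1}-\alpha_j\to0$, the limit points of $\alpha_j$ form an interval. The function $\Xi$ is constant on it, so it is a single point. This point is a zero of $f$, because $\sum\lambda_j=\infty$.

The map $\alpha\mapsto\alpha+S\lambda_jf(\alpha)$ is increasing on $[-1,1]$ and sends $\frac14$ to $\frac14+S\lambda_j/8$. For large $\tau_*$, (4.2) therefore preserves the inequality $\alpha_j\ge\frac14$. This proves the last assertion.

Now let $t\in[t_{j+1},t_{j+2}]$, and reach $t$ from chart $j$ by a step with parameter $\vartheta$. Put $a=\operatorname{tr}A_j$. By (3.4) and (3.14),
$$r^2=r_j^2\big(\vartheta+(1-\vartheta)a+O(\lambda_j^{3/2})\big),\qquad T-t=r_j^2\big(\vartheta+a+O(\lambda_j^{3/2})\big).$$
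Thus $(T-t)/r^2=1+a+O(\lambda_j^{3/2})$. With (2.5) we obtain
$$(T-t)R(p,t)=\frac q2(1-a)+O(\lambda_j^{3/2}).$$
Since $\tau_ja\to\ell/2$, (4.1) gives (1.3). ∎

By (1.3), the number $\ell$ does not depend on the chain.

### 4.2 Asymptotics of the profile

**Proposition 4.** *If $\ell=k$, then (1.4) holds.*

*Proof.* Put
$$U=\frac q{2R},\qquad V=U-(T-t),\qquad D^2=(T-t)|\log(T-t)| .$$
By (3.8), the sets $\Omega_j=\phi_j(\mathcal C_{L_j/4})$ are strictly nested. Fix a large $j_1$. In this proof, $o(1)$ denotes quantities that tend to $0$ uniformly as $j_1\to\infty$.

**An eikonal equation.** Let $p'\in\Omega_{j_1}$ and $t\in[t_{j_1+2},T)$. Let $j$ be the largest index with $p'\in\Omega_j$ and $t\ge t_{j+2}$. Let $x$ be the $\mathbb R^k$-coordinate of $p'$ in $\phi_j$. By maximality and (3.8),
$$t<t_{j+3}\qquad\text{or}\qquad|x|\ge cL_j.\tag{4.3}$$

Recenter $\phi_j$ at $x$ and apply Lemma 5 with $\lambda=\lambda_j$. Since $\tau_jA_j\to\frac12I$, (3.14) shows that the recentered chart predicts the singular time
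$$T+r_j^2\big(\gamma_j+u_j(x)-1\big)=T+\tfrac14\lambda_jr_j^2\big((1+o(1))|x|^2+O(\langle x\rangle)\big).$$

We check that Lemma 5(a) provides a chart at $(p',t)$. The first step of the new chain occurs before $t_{j+2}$. If $|x|\ge cL_j$, the new chain ends before the index $J$, by Lemma 5(b). If $t<t_{j+3}$, then $T-t\ge cr_j^2$, whereas the index $J$ cannot be reached before time $T-C\lambda_jr_j^2$.

Lemma 5(a), (2.4) and (2.5) now give, at $(p',t)$,
$$V=\tfrac14\lambda_jr_j^2\big((1+o(1))|x|^2+O(\langle x\rangle)\big),\qquad|\nabla V|=\tfrac12\lambda_jr_j\big((1+o(1))|x|+O(1)\big).\tag{4.4}$$
They also give $c\lambda_jr_j^2\le U\le Cr_j^2$, so that $|\log U|=(1+o(1))\tau_j$.

Define
$$H=\int_0^{V_+}\Big(\frac{|\log(T-t+v)|}{v}\Big)^{1/2}dv .$$
For $0<v\le V$ we have $|\log U|\le|\log(T-t+v)|\le|\log U|+\log(V/v)$. Hence
$$H=(2+o(1))\sqrt{V_+|\log U|}.\tag{4.5}$$

Call $p'$ *outer* if $|x|\ge L_j^{1/2}$, and *inner* otherwise. At outer points, (4.4) gives $V>0$ and
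$$|\nabla H|=1+o(1).$$

At inner points, (4.3) forces $t<t_{j+3}$, so $r_j^2$ is comparable to $T-t$. By Lemma 1, $g(t)\le2g(t_j)$ on $\Omega_j$. Therefore inner points satisfy
$$|V|=o(T-t),\qquad H+d_{g(t)}(p,\cdot)\le CL_j^{1/2}r_j=o(D).$$
The point $p$ is inner. On $\partial\Omega_{j_1}$ we have $j=j_1$, and $H\ge h_1$ for some $h_1>0$ independent of $t$.

**Integration.** Let $T-t+d^2$ be small, depending on $j_1$. Consider a minimizing geodesic from $p$ to $p'$. While it stays in $\Omega_{j_1}$, we have $H\le(1+o(1))d+o(D)<h_1$ along it. So it never leaves $\Omega_{j_1}$, and this bound holds at $p'$.

Conversely, follow $-\nabla H/|\nabla H|$ from $p'$ until the curve meets the closure of the inner set. The curve cannot reach $\partial\Omega_{j_1}$, and its length is at most $(1+o(1))H(p')$. Together, the two bounds give
$$H(p')=(1+o(1))d+o(D).$$

We have $V\ge-o(T-t)$, so $T-t\le2U$ and $D^2\le2U|\log U|$. Then (4.5) yields
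$$(1+o(1))\,U=T-t+\frac{d^2}{4|\log U|}.$$
This implies $cU\le T-t+d^2\le CU|\log U|$. So $|\log U|$ may be replaced by $|\log(T-t+d^2)|$. Since $j_1$ is arbitrarily large, (1.4) follows. ∎

### 4.3 Proof of Theorem 1

Fix $\eta\le1/4$ so small that $r^2R$ and $r^2|\mathrm{Rm}|$ lie between positive constants at the center of any $\eta$-neck of scale $r$.

**Proof of the criterion (ii).** Let $\epsilon_0$ be at most the constant of Theorem 3 for $K=n$ and this $\eta$. Rescale so that $\sup|\mathrm{Rm}_{g_0}|=1$, and put $Z=\{|\mathrm{Rm}_{g_0}|\ge c_0\}$, where $c_0\le\frac12$. Call a finite $T'\in(0,T]$ *admissible* if
$$(T'-t)R\le n\qquad\text{on }M\times[0,T').$$
Small values of $T'$ are admissible. Some point has $|\mathrm{Rm}_{g_0}|\ge\frac12$, and it is the center of a neck. Hence every admissible $T'$ is at most a constant $\bar T=\bar T(\mathfrak C)$.

Let $T'$ be admissible. We claim that
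$$(T'-t)R\le n/2\qquad\text{on }M\times[0,T').\tag{4.6}$$
On $Z$, Theorem 3 applied on $[0,T')$ gives $(T'-t)R\le\frac{n-1}2+\frac14$.

A point of $\partial Z$ has $|\mathrm{Rm}_{g_0}|=c_0$. It is the center of a neck with $r^2\ge c/c_0\ge2\bar T$, provided $c_0$ is small. For small $\epsilon_0$, Lemma 1 gives $|\mathrm{Rm}|\le3c_0$ on $\partial Z\times[0,T')$. On $M\setminus Z$ we apply the maximum principle to
$$(\partial_t-\Delta)|\mathrm{Rm}|^2\le C|\mathrm{Rm}|^3 .$$
If $c_0\bar T$ is small, it gives $|\mathrm{Rm}|\le4c_0$ there. After decreasing $c_0$ once more, we obtain (4.6).

The supremum $T^*$ of the admissible times is admissible. Suppose that $T^*<T$. Then the curvature is bounded on an interval slightly longer than $[0,T^*]$, and (4.6) makes a slightly larger time admissible. This is impossible, so $T=T^*\le\bar T$ and $R\le n/(T-t)$.

We have shown that the curvature is bounded off $Z$, so $\Sigma\subset Z$. Points of $Z$ remain centers of $\eta$-necks, which gives $|\mathrm{Rm}|\le C/(T-t)$. Theorem 3(c) gives (1.2). Each $p\in\Sigma$ falls under case (S) of Proposition 2. By (3.8) and (4.1), $(M,(T-t_j)^{-1}g(t_j),p)$ converges to a member of $\mathfrak C$. This proves (ii).

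**Proof of (1.2) on $\mathcal O$.** Let $g_0\in\mathcal O$. Its flow satisfies (3.1) for some $K$. Let $\epsilon=\epsilon(K,\eta)$ be given by Theorem 3.

Each $p\in\Sigma$ is the center of an $\epsilon/2$-neck at some time. At that time, all points of a neighborhood of $p$ are centers of $\epsilon$-necks. Finitely many such open neighborhoods cover the compact set $\Sigma$. Outside their union, the curvature is bounded on $[0,T)$ by compactness. Theorem 3(a) and (c) now give (1.2).

**Proof of openness.** We have $\max|\mathrm{Rm}|\to\infty$ as $t\to T$. By (1.2), there is $\bar t\in(0,T)$ at which every point with $|\mathrm{Rm}|\ge\frac12c_0\max|\mathrm{Rm}|$ is the center of an $\epsilon_0/2$-neck. So all metrics sufficiently $C^\infty$-close to $g(\bar t)$ satisfy the hypothesis of (ii).

Let $g_0^{(i)}$ be smooth metrics converging to $g_0$ in $C^0$. Consider their Ricci–DeTurck flows with background $g(t)$. On $[0,\bar t]$, the difference $h$ from $g(t)$ satisfies
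$$\big(\partial_t-(g+h)^{ab}\nabla_a\nabla_b\big)|h|^2\le C|h|^2$$
as long as $|h|$ is small, where norms and derivatives now refer to $g(t)$. By the maximum principle and the interior estimates of [Si], these flows exist on $[0,\bar t]$ for large $i$ and converge smoothly to $g(\bar t)$ at time $\bar t$. They are isometric to the Ricci flows $g^{(i)}(t)$. Part (ii), applied at time $\bar t$, gives $g_0^{(i)}\in\mathcal O$ for large $i$. ∎

### 4.4 Proof of Theorem 2

Each $p\in\Sigma$ is the center of arbitrarily precise necks, so it has a chain in case (S). Parts (i) and (ii) are therefore Propositions 3 and 4.

**Stability of nondegeneracy.** Suppose that all singular points of $g(t)$ are nondegenerate. Suppose also that $g_0^{(i)}\to g_0$ in $C^0$, and that each $g^{(i)}(t)$ has a degenerate singular point $p_i$.

Take $\bar t$ as in Section 4.3. After pulling back each flow by a fixed diffeomorphism, we have $g^{(i)}(\bar t)\to g(\bar t)$ smoothly. Hence $g^{(i)}\to g$ smoothly on compact subintervals of $[\bar t,T)$, and $\liminf T^{(i)}\ge T$. By Theorem 1(ii), all these flows satisfy (3.1) with $K=n$ from time $\bar t$ on. In particular
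$$T^{(i)}-t\le\frac n{\max R^{(i)}(\cdot,t)} .$$
Letting $i\to\infty$ and then $t\to T$ shows that $T^{(i)}\to T$.

Pass to a subsequence with $p_i\to p$. By the proof of Theorem 1(ii), $p_i$ is the center of an $\epsilon_0$-neck at time $\bar t$. Theorem 3(b) gives $(T^{(i)}-t)R^{(i)}(p_i,t)\ge\frac34$. In the limit, $(T-t)R(p,t)\ge\frac34$, so $p\in\Sigma$.

Take a chain for $g$ at $p$. Since $p$ is nondegenerate, we can fix a large $j$ with $\frac13I\le\tau_jA_j\le\frac23I$. By (3.8), (3.14) and (3.16), chart $j$ extends beyond the radius $L_j$ and satisfies all the conditions of a $\lambda_j$-good chart strictly.

Translate this chart to $p_i$ and normalize it for $g^{(i)}(t_j)$. The resulting data converge to those of chart $j$; for $\omega$ this follows from $C^3$ convergence and Taylor's theorem. So for large $i$ we have a $\lambda_j$-good chart at $p_i$ with $\tau_jA\ge\frac14I$. Propositions 2 and 3 show that $p_i$ is nondegenerate, a contradiction.

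**Existence.** Let $N=\mathbb S^q$. Embed $\mathcal C_3$ in a coordinate ball of $M$, as a tubular neighborhood of $\mathbb S^q\subset\mathbb R^{q+1}\subset\mathbb R^n$. Fix a small $\lambda>0$. For $0<\rho\le\sqrt\lambda$, glue
$$dx^2+\big(\rho^2+\tfrac14\lambda|x|^2\big)g_N$$
to a fixed metric on $M$, using a fixed cutoff that equals $1$ on $\mathcal C_2$.

At a point with $|x_0|\le1$, translation and dilation give a chart of radius $L(\lambda)$ with
$$r^2=\rho^2+\tfrac14\lambda|x_0|^2,\qquad b=\frac{\lambda x_0}{2r},\qquad A=\frac\lambda2I,\qquad e=0 .$$
Since $|b|\le\sqrt\lambda$, all points of $\mathcal C_1$ are centers of $\epsilon_0$-necks. As $\rho\to0$, the curvature stays bounded outside $\mathcal C_1$ and its maximum tends to infinity. For small $\rho$, Theorem 1(ii) applies, and its proof gives $\Sigma\subset\mathcal C_1$.

Let $p\in\Sigma$, with the chart above. Suppose that $|b|>\lambda L(\lambda)$. Choose $\lambda'\in(\lambda,\sqrt\lambda]$ with $\lambda'L(\lambda')=|b|$. Restricted to the radius $L(\lambda')$, the chart is $\lambda'$-good. Then (3.14) gives $|b|\le C\lambda'$, which is false for small $\lambda$.

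Hence the chart is $\lambda$-good, and $\tau_0A=\frac12I$ with $\tau_0=1/\lambda$. By Proposition 3, $p$ is nondegenerate. ∎

## References

[AK1] S. Angenent and D. Knopf. An example of neckpinching for Ricci flow on $S^{n+1}$. *Math. Res. Lett.* 11, 2004.

[AK2] S. Angenent and D. Knopf. Precise asymptotics of the Ricci flow neckpinch. *Comm. Anal. Geom.* 15, 2007.

[BK] J. Bricmont and A. Kupiainen. Universality in blow-up for nonlinear heat equations. *Nonlinearity* 7, 1994.

[BL] R. Bamler and Y. Lai. Cylindrical Ricci flows and the PDE-ODI principle. arXiv:2611.29246. See also arXiv:2512.25050 for mean curvature flow.

[CDS] K. Choi, P. Daskalopoulos and N. Šešum. Formation and structural stability of nondegenerate neckpinches. arXiv:2609.08112.

[CHNW] J. Chen, T. Y. Hou, V. T. Nguyen and Y. Wang. On the stability of blowup solutions to the complex Ginzburg-Landau equation in $\mathbb R^d$. arXiv preprint, July 2024.

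[CIKS] T. Carson, J. Isenberg, D. Knopf and N. Šešum. Singularity formation of complete Ricci flow solutions. arXiv:2001.06098.

[CM] T. H. Colding and W. P. Minicozzi II. Singularities of Ricci flow and diffeomorphisms. *Publ. Math. IHÉS*, 2025.

[CMR] C. Collot, F. Merle and P. Raphaël. Stability of ODE blow-up for the energy critical semilinear heat equation. *C. R. Math.* 355, 2017.

[CZ] B.-L. Chen and X.-P. Zhu. Uniqueness of the Ricci flow on complete noncompact manifolds. *J. Differential Geom.* 74, 2006.

[EMT] J. Enders, R. Müller and P. Topping. On Type-I singularities in Ricci flow. *Comm. Anal. Geom.* 19, 2011.

[FL] H. Fang and Y. Li. Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow. arXiv:2510.20320. See also arXiv:2605.17001.

[GK] Z. Gang and D. Knopf. Universality in mean curvature flow neckpinches. *Duke Math. J.* 164, 2015.

[GKS] Z. Gang, D. Knopf and I. M. Sigal. Neckpinch dynamics for asymmetric surfaces evolving by mean curvature flow. *Mem. Amer. Math. Soc.*, 2018.

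[HNW] T. Y. Hou, V. T. Nguyen and Y. Wang. $L^2$-based stability of blowup with log correction for semilinear heat equation. arXiv:2404.09410.

[HV] M. A. Herrero and J. J. L. Velázquez. Blow-up behaviour of one-dimensional semilinear parabolic equations. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 10, 1993.

[IKS] J. Isenberg, D. Knopf and N. Šešum. Ricci flow neckpinches without rotational symmetry. *Comm. Partial Differential Equations* 41, 2016.

[KO] D. Kim and T. Ozuch. Blowdowns along Ricci flow in dimension four. arXiv:2611.00139.

[Lu] P. Lu. A local curvature bound in Ricci flow. *Geom. Topol.* 14, 2010.

[MT] J. Morgan and G. Tian. *Ricci Flow and the Poincaré Conjecture*. Clay Math. Monographs 3, 2007.

[P] G. Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.

[Sh] H. Shin. Open full-metric formation and local marked first-order asymptotic moduli of FIK blowdown singularities. arXiv:2608.08533.

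[Si] M. Simon. Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature. *Comm. Anal. Geom.* 10, 2002.

[SS] F. Schulze and N. Šešum. Stability of neckpinch singularities. arXiv:2006.06118.

[SX] A. Sun and J. Xue. Mean curvature flows with cylindrical singularities II: stability and genericity. arXiv:2609.19390. Part I is arXiv:2210.00419.
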